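\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\TT}{\mathrm{TT}}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\CK}{\mathsf C}
\newcommand{\hg}{\hat g}
\newcommand{\bg}{\bar g}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Rough data and scattering near Lorentz cones]{Rough data and scattering for the Einstein flow near Lorentz cones}
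\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Andersson and Moncrief showed that the Lorentz cone over a closed, stable, negative Einstein space of dimension $n\ge3$ with smooth moduli space is future stable under constant mean curvature vacuum perturbations which are small in $H^s\times H^{s-1}$, $s>n/2+1$. We lower the threshold to $s>(n+1)/2$ for $n=3,4,5$ and to $s>n/2+2/3$ for $n\ge6$, with no condition on the mean curvature. For the Milne model this gives $s>2$.

We also replace the decay estimate by a classification. For every closed negative Einstein space, stable or not, the smooth vacuum spacetimes which approach the cone at a power rate correspond bijectively, up to isometry, to the decaying transverse traceless solutions of the linearized equations. This determines exactly which rates of convergence occur.

Under a spectral condition which always holds in $3+1$ dimensions, the correspondence linearizes the Einstein flow, and it relates Cauchy data to asymptotic data with no loss of derivatives, for the same range of $s$.
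\end{abstract}

\maketitle

\section{Introduction}

Let $(M,\gamma)$ be a closed connected Riemannian manifold of dimension $n\ge3$ with
$$\Ric[\gamma]=-(n-1)\gamma .$$
The Lorentz cone $-dt^2+t^2\gamma$ on $(0,\infty)\times M$ solves the vacuum Einstein equations. For $n=3$ it is a spatially compact Milne model.

Andersson and Moncrief \cite{AM2}, extending the $3+1$ dimensional results of \cite{AM1,Re}, proved that the cone is stable to the future if $\gamma$ is stable and its deformation space is integrable. Their data have constant mean curvature (CMC) and are close to those of the cone in $H^s\times H^{s-1}$, $s>n/2+1$. They obtain future completeness and an upper bound for the distance from the rescaled geometry to a limiting Einstein metric. Later work has added matter \cite{AF,JW1,FU} and allowed $M$ to be noncompact \cite{WY,JW2}. To our knowledge the literature contains no stability theorem for these cones below the classical threshold $n/2+1$, and no parametrization of the nearby solutions by data at infinity. This paper supplies both.

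\subsection{Linearized analysis}\label{sec:introlin}
Put
$$T=\log t,\qquad a=\frac{n-1}2,\qquad \hg=-dT^2+\gamma ,$$
so that the cone is $e^{2T}\hg$. We write spacetime metrics as $\bg=e^{2T}g$. As in \cite{FM,AM2}, a transverse traceless ($\TT$) linearized perturbation $\phi$ of $\hg$ obeys
\begin{equation}\label{eq:TT}
\partial_T^2\phi+2a\,\partial_T\phi+\LL\phi=0,\qquad
\LL\phi_{ij}=\nabla^*\nabla\phi_{ij}-2R_{ikjl}\phi^{kl}.
\end{equation}
A $\TT$ eigenvalue $\lambda<a^2$ of $\LL$ gives solutions proportional to $e^{-\mu T}$, with the two \emph{rates} $\mu=a\pm\sqrt{a^2-\lambda}$. All other eigenvalues give the rate $a$. Denote the positive rates by
$$\alpha_1<\alpha_2<\dots<\alpha_N ,$$
and let $\HH$ be the space of smooth, exponentially decaying $\TT$ solutions of \eqref{eq:TT}.

\subsection{Stability for rough data}
Set
\begin{equation}\label{eq:sn}
s_n=\frac{n+1}{2}\quad(n=3,4,5),\qquad s_n=\frac n2+\frac23\quad(n\ge6).
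\end{equation}
Our first result, Theorem \ref{thm:global}, is that under the hypotheses on $\gamma$ made in \cite{AM2}, the cone is future stable for all vacuum data which are close to it in $H^s\times H^{s-1}$ for some $s>s_n$. For $s\le n/2+1$ this norm gives no pointwise control of the shear or of the Christoffel symbols.

Local solutions at this regularity are known from work of Tataru \cite{Ta} and Smith and Tataru \cite{ST}, which we use. For $n=3$ see also Klainerman and Rodnianski \cite{KR} and Q.~Wang \cite{QW}. We do not reach the endpoint $s=2$ of the local theorem of Klainerman, Rodnianski and Szeftel \cite{KRS}.

To make the local theory global we need a purely hyperbolic gauge in which all modes, including the unphysical ones, are damped. We require that the projection to $(M,\gamma)$ be a wave map and that
\begin{equation}\label{eq:introgauge}
\Box_{\bg}T=-(n-1)e^{-2T}.
\end{equation}
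Gauge source functions go back to Friedrich \cite{Fr1}, and Ringstr\"om \cite{Ri} used them to obtain damping under accelerated expansion. With the choice \eqref{eq:introgauge}, the linearized equations for the metric, the gauge error and the residual diffeomorphisms all take the form \eqref{eq:TT}, with a self-adjoint spatial operator.

\subsection{Asymptotic data}
Our second result, Theorem \ref{thm:class}, needs neither stability nor integrability. To each $\phi\in\HH$, of any size, it attaches a vacuum metric $e^{2T}W(\phi)$, defined for large $T$, with
$$W(\phi)=\hg+\phi+\text{terms of faster decay}.$$
Every smooth vacuum spacetime converging to the cone like a power of $t$ is isometric to one of these, and $\phi$ is unique up to the finite group $\Isom(M,\gamma)$. This applies to all smooth solutions given by the stability theorem, with $\gamma$ replaced by their limit. It follows that the possible rates of convergence are exactly $\alpha_1,\dots,\alpha_N$. That the upper bound could be made sharp was anticipated in \cite[\S7]{AM2}.

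If $\LL>8a^2/9$, which is automatic for $n=3$, then $W$ is canonical and conjugates the Einstein flow to \eqref{eq:TT}. Our third result, Theorem \ref{thm:noloss}, shows that small Cauchy data and asymptotic data then control each other in $H^s\times H^{s-1}$, for every $s>s_n$.

The closest analogues concern a positive cosmological constant, see Friedrich \cite{Fr2}, Hintz \cite{Hi} and Cicortas \cite{Ci}. As in \cite{Hi}, we improve an approximate solution and then solve backwards from infinity. Here, however, all but finitely many modes oscillate forever, so the asymptotic datum is a solution of a wave equation rather than a tensor on a conformal boundary.

\subsection{Overview of this paper}
Section \ref{sec:ein} recalls what is needed about Einstein spaces. Section \ref{sec:evol} introduces the gauge and studies the linearized equations. Sections \ref{sec:local} and \ref{sec:energy} contain the local theory and the energy estimate. The three main theorems are stated and proved in sections \ref{sec:global}, \ref{sec:ends} and \ref{sec:noloss}. The appendix deals with the approximation of rough vacuum data by smooth ones.

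\subsection{Preliminaries and notation}
The index $0$ refers to $T$, and $L_\xi$ is the Lie derivative. Vector fields and one-forms are identified by $\hg$. The connection of $\hg$ is $D$, so $Du$ includes $\partial_Tu$. Lengths of tensors are measured with the $D$-parallel metric $dT^2+\gamma$. Sobolev and supremum norms are taken over $M$, and for real $s$ we put
$$u[T]=(u,\partial_Tu)(T),\qquad \|u[T]\|_s=\|u(T)\|_{H^s}+\|\partial_Tu(T)\|_{H^{s-1}} .$$
The sign of the second fundamental form is such that the cone induces the data $(g_0,k_0)=(\gamma,\gamma)$ at $t=1$.

For $\beta>0$, let $\OO_\beta$ be the space of germs at $T=\infty$ of smooth tensor fields $u$ with
$$\|D^ku(T)\|_\infty=O(e^{-\beta'T})\quad\text{for all $k\ge0$ and all $\beta'<\beta$},$$
and let $\OO_+=\bigcup_{\beta>0}\OO_\beta$. Then $\OO_\beta\cdot\OO_\sigma\subset\OO_{\beta+\sigma}$. Continuous linear operators on smooth tensors on $M$, applied at each time, preserve $\OO_\beta$.

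\section{Negative Einstein spaces}\label{sec:ein}

\subsection{The Lichnerowicz Laplacian}
Let $\Delta_L=\nabla^*\nabla+\cdots$ be the Lichnerowicz Laplacian of $\gamma$, and set
$$A=\Delta_L+4a .$$
On functions and one-forms $\Delta_L$ is the Hodge Laplacian, so $A\ge4a$ there. On symmetric 2-tensors $A=\LL$. Let $\lambda_{\min}$ be the least eigenvalue and $\lambda_+$ the least positive eigenvalue of $\LL$ on all symmetric 2-tensors. Since $\LL\gamma=4a\gamma$, both are at most $4a$. We let $A$ act on spacetime tensors componentwise, that is on $h_{00},h_{0i},h_{ij}$ and on $\xi_0,\xi_i$. Then $A\ge\lambda_{\min}$, its positive eigenvalues are at least $\lambda_+$, and $\ker A=\ker\LL$.

Because $\gamma$ is Einstein, $A$ commutes with $d$, $\dv$, $\tr$, $f\mapsto f\gamma$ and $Y\mapsto L_Y\gamma$, see \cite{Li}. Let $\CK Y$ be the trace-free part of $L_Y\gamma$. By Bochner's formula $\CK$ is injective. Hence the self-adjoint elliptic operator $\dv\CK$ is invertible, and $\Isom(M,\gamma)$ is finite. Each symmetric 2-tensor splits uniquely as
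$$S=S^{\TT}+\CK Y+f\gamma ,$$
and $S\mapsto S^{\TT}$ commutes with $A$. For a spacetime tensor $h$, we write $h^{\TT}$ for the $\TT$ part of $h_{ij}$.

\subsection{Stability and the deformation space}
Let $\Pi_0$ be the $L^2$ projection onto $\ker A$.

\begin{definition}
The metric $\gamma$ is {\bf stable} if $\LL\ge0$. It is {\bf integrable} if there is a smooth family of metrics $\gamma_q$, for $q\in\ker\LL$ near $0$, such that $\gamma_0=\gamma$, $\Ric[\gamma_q]=-2a\gamma_q$, $\Pi_0(\gamma_q-\gamma)=q$, and the identity $(M,\gamma_q)\to(M,\gamma)$ is harmonic.
\end{definition}

An integrable deformation space in the sense of \cite{AM2} gives such a family when it is written as a graph over its tangent space. We put $\hg_q=-dT^2+\gamma_q$.

\subsection{Examples}\label{sec:examples}
Many stable integrable spaces are listed in \cite[\S\S2--3]{AM2}. If $\gamma$ is hyperbolic, the Weitzenb\"ock formula \cite[\S12.H]{Be} gives $\LL\ge n-2$, and the eigentensors with eigenvalue $n-2$ are the trace-free Codazzi tensors. Thus
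\begin{equation}\label{eq:nonres}
\lambda_{\min}>\tfrac89a^2
\end{equation}
holds for every closed hyperbolic 3-manifold, and for every closed hyperbolic 4-manifold without nonzero trace-free Codazzi tensors.

\section{The Einstein evolution equations}\label{sec:evol}

\subsection{The gauge condition}
For a Lorentz metric $g$, with gradient $\nabla T$, define
\begin{align*}
V^\lambda&=g^{\mu\nu}\big(\Gamma[g]^\lambda_{\mu\nu}-\Gamma[\hg]^\lambda_{\mu\nu}\big),\\
\Upsilon(g)&=V-2a(\nabla T+\partial_T),\\
\RR(g)&=2\Ric[g]-L_Vg+2a\,\partial_Tg+4a(g+dT^2),
\end{align*}
and the linear operators
$$K_g\xi=L_\xi g+2\xi^0g,\qquad B_gS=\dv_gS-\half d\tr_gS+2a\,S(\nabla T,\cdot).$$
Let $\tau$ denote the tension field of maps with source metric $\bg=e^{2T}g$ and target metric $\hg$. The conformal transformation rule for the Christoffel symbols gives
\begin{equation}\label{eq:tension}
\Upsilon(g)=-e^{2T}\tau(\mathrm{id})-2a\,\partial_T .
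\end{equation}
So $\Upsilon=0$ is the gauge described in the introduction.

\begin{lemma}
We have
\begin{gather}
2\Ric[\bg]=\RR(g)+K_g\Upsilon(g),\label{eq:ricci}\\
B_g\RR(g)+B_gK_g\Upsilon(g)=0 .\label{eq:bianchi}
\end{gather}
\end{lemma}

\begin{proof}
In dimension $n+1$,
$$\Ric[\bg]=\Ric[g]-2a(\nabla^2T-dT^2)-(\Box_gT+2a\,g^{00})g .$$
Since $V^0=-\Box_gT$, the last bracket equals $-\Upsilon^0-2a$. Also $L_\Upsilon g=L_Vg-4a\nabla^2T-2a\,\partial_Tg$. Substitution gives \eqref{eq:ricci}. Finally $B_gS=e^{2T}(\dv_{\bg}S-\half d\tr_{\bg}S)$, so \eqref{eq:bianchi} is the contracted Bianchi identity.
\end{proof}

By DeTurck's computation \cite{DT}, $\RR(g)$ is the sum of $-g^{\mu\nu}D_\mu D_\nu g$ and a polynomial of degree two in $Dg$, whose coefficients are smooth functions of $x\in M$ and $g$. Thus the \emph{reduced equation} $\RR(g)=0$ is an autonomous quasilinear wave system. Each $\hg_q$ satisfies $\RR=0$ and $\Upsilon=0$.

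\subsection{The linearized Einstein equations}
Write $K=K_{\hg}$, $B=B_{\hg}$ and
$$P=\partial_T^2+2a\,\partial_T+A .$$

\begin{lemma}\label{lem:lin}
The linearizations of $\RR$ and $\Upsilon$ at $\hg$ are $P$ and $B$, and
\begin{equation}\label{eq:comm}
BK=-P,\qquad PK=KP,\qquad PB=BP .
\end{equation}
There is an operator $J$, acting on each slice and independent of $T$, with $BJ=1$ and $PJ=JP$.
\end{lemma}

\begin{proof}
The linearization of $2\Ric[g]-L_Vg$ is the Lichnerowicz operator of the product $\hg$, which is $\partial_T^2+\Delta_L$. The linearizations of $V$ and $\nabla T$ in the direction $h$ are $\dv h-\half d\tr h$ and $h(\partial_T,\cdot)$. This proves the first claim.

The operator $\dv-\half d\tr$ sends $K\xi$ to $\Box\xi+\Ric[\hg]\xi-2a\,d\xi^0$, while $(K\xi)(\partial_T,\cdot)=\partial_T\xi-d\xi^0+2\xi_0\,dT$. Hence
$$BK\xi=\Box\xi+\Ric[\hg]\xi-2a\,\partial_T\xi-4a\,\xi_0\,dT=-P\xi .$$
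By \eqref{eq:ricci}, $P+KB$ is twice the linearized Ricci operator. Covariance and the Bianchi identity give $(P+KB)K=0$ and $B(P+KB)=0$, and the rest of \eqref{eq:comm} follows.

For $h=f\,dT^2-\frac1nf\gamma+\CK Y$ one computes
$$Bh=-2af\,dT+\dv\CK Y+(1-\tfrac1n)\,d_Mf ,$$
where $d_M$ is the spatial differential. So $Bh=\eta$ has a unique solution $h=J\eta$ of this form. The operator $J$ commutes with $\partial_T$ and with $A$.
\end{proof}

\begin{lemma}\label{lem:split}
There is a linear operator $\Xi$ from symmetric 2-tensors to vector fields which preserves each $\OO_\beta$, vanishes on $\TT$ tensors, and satisfies $\Xi K=1$. If $Ph=0$ and $Bh=0$, then
$$h=h^{\TT}+K\Xi h,\qquad Ph^{\TT}=0,\qquad P\,\Xi h=0 .$$
\end{lemma}

\begin{proof}
Write $h_{00}=-2\zeta$, $h_{0i}=X_i$, $h_{ij}=S_{ij}$. The variation of $e^T$ times the Weingarten map of the slices is
$$\kappa(h)=\half(\partial_TS-L_X\gamma)-\zeta\gamma .$$
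For $h=K(\xi^0\partial_T+Y)$ we have $S=L_Y\gamma+2\xi^0\gamma$ and $\kappa=\nabla^2\xi^0-\xi^0\gamma$, with the Hessian of $\gamma$. Define $\Xi h=\xi^0\partial_T+Y$ by
$$(\Delta-n)\xi^0=\tr\kappa(h),\qquad \dv\CK Y=\dv\big(S-\tfrac1n(\tr S)\gamma\big),$$
where $\Delta=-\nabla^*\nabla$. The stated properties of $\Xi$ follow.

If $Ph=0$ and $Bh=0$, then $h$ solves the linearized Einstein equations. In particular it solves the linearized constraints
$$\mathrm{Scal}'(S)+2(n-1)\tr\kappa=0,\qquad \dv\kappa-d\tr\kappa=0 .$$
So do $h^{\TT}$ and $K\Xi h$, and hence so does $h'=h-h^{\TT}-K\Xi h$. By construction $h'$ has $S'=f\gamma$ and $\tr\kappa'=0$. The first constraint reads $(n-1)(n-\Delta)f=0$, so $f=0$. Then $\kappa'=-\half\CK X'$, and the second constraint gives $X'=0$. It follows that $\zeta'=0$, so $h'=0$. Finally, $P$ commutes with the $\TT$ projection, and $P\,\Xi h=-B(h-h^{\TT})=0$.
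\end{proof}

\subsection{The damped wave equation}\label{sec:damped}
Let $\Pi$ be the spectral projection of $A$ for the eigenvalues $\lambda\le a^2$. It has finite rank. Write $u_-=\Pi u$ and $u_+=u-u_-$. If $Pu=0$, then $y=e^{aT}u_+$ solves
\begin{equation}\label{eq:undamped}
\partial_T^2y+(A-a^2)y=0 ,
\end{equation}
which conserves a norm equivalent to $\|y[T]\|_s$. The part $u_-$ solves finitely many damped oscillator equations. So each smooth solution is a finite sum of components with rates defined as in section \ref{sec:introlin}, and it lies in $\OO_\beta$ exactly when its components of rate less than $\beta$ vanish. Set
$$\nu=\sqrt{\max(0,a^2-\lambda_{\min})},\qquad \mu_\pm=a\pm\nu,\qquad \omega(T)=(1+|T|)e^{-aT+\nu|T|}.$$
All rates lie in $[\mu_-,\mu_+]$. The solution operator $U(T):u[0]\mapsto u[T]$ has norm at most $C\omega(T)$ with respect to $\|\cdot\|_s$, for all real $T$.

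If $\gamma$ is stable and $\Pi_0\big(u+\frac1{2a}\partial_Tu\big)(0)=0$, there is no component of rate zero. In that case, for $T\ge0$,
\begin{equation}\label{eq:lindecay}
\|U(T)u[0]\|_s\le C(1+T)e^{-\alpha_0T}\|u[0]\|_s,\qquad \alpha_0=a-\sqrt{\max(0,a^2-\lambda_+)} .
\end{equation}

\begin{lemma}\label{lem:onto}
For every $\beta>0$, the map $P:\OO_\beta\to\OO_\beta$ is onto.
\end{lemma}

\begin{proof}
On the range of $1-\Pi$, use Duhamel's formula for \eqref{eq:undamped}, integrating from a finite time if $\beta\le a$ and from infinity if $\beta>a$. On each remaining eigenspace, $P$ is a product of two factors $\partial_T+\mu$ with $\mu$ real, and each is inverted in the same way. Higher time derivatives are estimated from the equation.
\end{proof}

\section{Local existence}\label{sec:local}

We use the following result of Smith and Tataru \cite{ST} for $n=3,4,5$, and of Tataru \cite{Ta} for $n\ge6$. The unknown may be vector valued, as the principal part is scalar, cf.\ \cite[\S1.2]{AIT}.

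\begin{thm}[\cite{ST,Ta}]\label{thm:ST}
Let $s>s_n$. Consider on $\mathbb R^{1+n}$ the system
$$G^{\mu\nu}(Z)\partial_\mu\partial_\nu Z=H^{\mu\nu}(Z)(\partial_\mu Z,\partial_\nu Z),$$
where $G$ is Lorentzian, $G^{00}=-1$, and $G,G^{-1},H$ are smooth and bounded with all derivatives. For each $R$ there are $T_R,C_R>0$ such that smooth compactly supported data of norm at most $R$ in $H^s\times H^{s-1}$ have a smooth solution on $[-T_R,T_R]$, with
$$\|Z\|_{L^\infty H^s}+\|\partial Z\|_{L^\infty H^{s-1}}+\|\partial Z\|_{L^2L^\infty}\le C_R .$$
\end{thm}

\begin{remark}
The value of $s_n$ enters only through this theorem. In \cite{AIT} the threshold $(n+1)/2$ is quoted for all $n\ge3$, and with that version our results hold for $s>(n+1)/2$ in every dimension. In \eqref{eq:sn} we have kept to the ranges of the original papers.
\end{remark}

We need a version on $M$ whose bound is linear in the distance to an equilibrium. Until the end of section \ref{sec:global} we fix $s>s_n$, and whenever $\hg_q$ appears $\gamma$ is assumed integrable.

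\begin{prop}\label{prop:local}
For each $\ell>0$ there are $\delta_\ell,C_\ell>0$ with the following property. Let smooth Cauchy data for $u=g-\hg_q$ be given at $T_0$, with $d=\|u[T_0]\|_s$ and $|q|+d\le\delta_\ell$. Then $\RR(g)=0$ has a smooth solution for $T\in I=[T_0-\ell,T_0+\ell]$, and
$$\sup_I\|u[T]\|_s+\|Du\|_{L^2(I;L^\infty)}\le C_\ell\,d .$$
\end{prop}

\begin{proof}
By iteration it is enough to treat one $\ell>0$. We may take $T_0=0$ and $d>0$. Choose finitely many charts onto $\{|x|<4\}$ whose unit balls cover $M$. Since $u=0$ is a solution, in each chart $v=u/d$ solves
\begin{equation}\label{eq:v}
G^{\mu\nu}\partial_\mu\partial_\nu v=F_0+F_1(\partial v)+F_2(\partial v,\partial v),\qquad G^{00}=-1,
\end{equation}
where the coefficients are smooth functions of $v$ and $y=(x,q,d)$, also at $d=0$. By Sobolev embedding, $|v(0)|\le R_0$ on $\{|x|\le3\}$ for a fixed $R_0$.

Modify the coefficients outside the set where $|v|\le R_0+1$, $|x|\le2$ and $|q|+|d|\le\delta$, so that $G$ is the Minkowski matrix and $F_i=0$ outside a slightly larger compact set. For small $\delta$ this can be done keeping $G^{00}=-1$ and $G^{ij}$ positive definite. Now regard $y$ as an unknown, add a scalar unknown $\theta$, and consider
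\begin{gather*}
G^{\mu\nu}\partial_\mu\partial_\nu v=F_0\,(\partial_T\theta)^2+F_1(\partial v)\,\partial_T\theta+F_2(\partial v,\partial v),\\
G^{\mu\nu}\partial_\mu\partial_\nu y=0,\qquad G^{\mu\nu}\partial_\mu\partial_\nu\theta=0 .
\end{gather*}
As data for $Z=(v,y,\theta)$ take those of $(u/d,(x,q,d),T)$, multiplied by a cutoff which equals one for $|x|\le2$ and vanishes for $|x|\ge3$.

This system does not depend on $q$ or $d$, and the data are uniformly bounded in $H^s\times H^{s-1}$. Theorem \ref{thm:ST} therefore gives a solution with uniform bounds for a uniform time. After shortening that time, the $L^2L^\infty$ bound gives $|v|\le R_0+1$. Finite speed of propagation for the last two equations gives $y=(x,q,d)$ and $\theta=T$ for $|x|\le3/2$. So $v$ solves \eqref{eq:v} there. By local uniqueness these solutions agree on the overlaps of the unit balls for a uniform time. Multiplying the bounds by $d$ completes the proof.
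\end{proof}

Given vacuum data $(g_0,k_0)$, put
\begin{equation}\label{eq:eps}
\eps=\|g_0-\gamma\|_{H^s}+\|k_0-\gamma\|_{H^{s-1}},
\end{equation}
and prescribe at $T=0$
\begin{equation}\label{eq:data}
\begin{gathered}
g=-dT^2+g_0,\qquad \partial_Tg_{ij}=2(k_0-g_0)_{ij},\\
\partial_Tg_{00}=-g^{ij}\partial_Tg_{ij},\qquad
\partial_Tg_{0i}=g^{jk}(D_jg_{ki}-\half D_ig_{jk}).
\end{gathered}
\end{equation}
Then $\bg$ induces $(g_0,k_0)$, we have $\Upsilon=0$ at $T=0$, and $\|(g-\hg)[0]\|_s\le C\eps$ for small $\eps$.

Let $g$ be a smooth solution of $\RR(g)=0$ with these data. By \eqref{eq:ricci}, the Einstein tensor of $\bg$ contracted with $\partial_T$ equals $\half g(\partial_T\Upsilon,\cdot)$ at $T=0$. The constraints therefore give $\partial_T\Upsilon=0$ there. By \eqref{eq:bianchi}, $\Upsilon$ solves the linear wave equation $B_gK_g\Upsilon=0$. So $\Upsilon\equiv0$, and $\bg$ is vacuum.

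\section{Energy estimate}\label{sec:energy}

Choose finitely many vector fields $X_i$ on $M$ with $\gamma^{-1}=\sum X_i\otimes X_i$, and in this section write $D_i=D_{X_i}$. After division by the coefficient of $\partial_T^2$, all our wave equations take the form
\begin{equation}\label{eq:form}
Pu=Qu+F,\qquad Q=2\sum b_iD_i\partial_T+\sum c_{ij}D_iD_j ,
\end{equation}
with scalar functions $b_i$ and $c_{ij}=c_{ji}$. Put
$$m(T)=\|(b,c)\|_\infty+\|D(b,c)\|_\infty .$$
The next two lemmas hold for any $\gamma$, and all fields in them are smooth. The energy is a variant of the corrected energy of \cite{AM2}, used only on the spectrum above $a^2$. There it gives bounds in both time directions.

\begin{lemma}\label{lem:energy}
There are $c_0,C>0$, depending only on $\gamma$ and the $X_i$, with the following property. Suppose $Pz=Qz+f$ and $\|(b,c)\|_\infty\le c_0$. Put $r=m\|z[T]\|_1+\|f\|_{L^2}$ and $y=e^{aT}z_+$, and define $E\ge0$ by
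$$E^2=\int_M|\partial_Ty|^2+\langle(A-a^2)y,y\rangle+\sum c_{ij}\langle D_iy,D_jy\rangle .$$
Then $E$ is uniformly equivalent to $e^{aT}\|z_+[T]\|_1$, and
\begin{equation}\label{eq:dE}
|\partial_TE|\le Ce^{aT}r,\qquad \|Pz_-\|_{L^2}\le Cr .
\end{equation}
For any two times $T,T'$,
\begin{equation}\label{eq:duhamel}
\|z[T]\|_1\le C\|U(T-T')z[T']\|_1+C\Big|\int_{T'}^T\omega(T-T'')\,r(T'')\,dT''\Big| .
\end{equation}
\end{lemma}

\begin{proof}
On the range of $1-\Pi$ the quadratic form of $A-a^2$ is equivalent to the square of the $H^1$ norm. This gives the equivalence for small $c_0$.

The range of $\Pi$ consists of smooth fields and has finite dimension, so $\|Qz_-\|_{L^2}\le Cm\|z[T]\|_1$. One integration by parts gives the same bound for $\Pi Qz$. This proves the estimate for $Pz_-$. It also shows that $Pz_+=Qz_++\tilde f$ with $\|\tilde f\|_{L^2}\le Cr$, that is,
$$\partial_T^2y+(A-a^2)y=2\sum b_iD_i(\partial_Ty-ay)+\sum c_{ij}D_iD_jy+e^{aT}\tilde f .$$
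Take the inner product with $\partial_Ty$ and integrate by parts, using $2\langle D_i\partial_Ty,\partial_Ty\rangle=X_i|\partial_Ty|^2$. The second derivatives on the right cancel against the derivative of the last term of $E^2$. What remains is $|\partial_TE^2|\le CmE^2+Ce^{aT}rE$, and $mE\le Ce^{aT}r$. This proves \eqref{eq:dE}.

For \eqref{eq:duhamel}, integrate the bound on $\partial_TE$ and apply Duhamel's formula to $z_-$. Note that $e^{-a(T-T')}\|z_+[T']\|_1$ is equivalent to $\|U(T-T')z_+[T']\|_1$.
\end{proof}

Let $\Lambda=(A+1+|\lambda_{\min}|)^{1/2}$. Its real powers commute with $P$, and they are pseudodifferential operators with scalar principal symbol \cite{Se}.

\begin{lemma}\label{lem:commute}
Let $k\ge1$ be real and let $u$ solve \eqref{eq:form}. Then $z=\Lambda^{k-1}u$ solves $Pz=Qz+f$, the norms $\|z[T]\|_1$ and $\|u[T]\|_k$ are equivalent, and
$$r\le C_k\big(m\|u[T]\|_k+\|(b,c)\|_{H^k}\|Du\|_\infty\big)+\|\Lambda^{k-1}F\|_{L^2}.$$
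\end{lemma}

\begin{proof}
We must bound $[\Lambda^{k-1},Q]u$. A term of $Qu$ has the form $cD_iw$, with $c$ a scalar function and $w=D_ju$ or $w=\partial_Tu$. Now
$$\Lambda^{k-1}(cD_iw)=c\,\Lambda^{k-1}D_iw+[\Lambda^{k-1}D_i,c]\,w-\Lambda^{k-1}\big((X_ic)w\big).$$
By the Kato--Ponce commutator estimate for operators of order $k$ \cite[\S3.6]{Tay} and Moser's product estimate, the $L^2$ norms of the last two terms are at most
$$C_k\big(\|c\|_{C^1}\|w\|_{H^{k-1}}+\|c\|_{H^k}\|w\|_\infty\big).$$
In the first term we move $\Lambda^{k-1}$ onto $u$. The principal symbols are scalar, so $[\Lambda^{k-1},D_iD_j]$ has order $k$ and $[\Lambda^{k-1},D_i]$ has order $k-1$. The error is therefore at most $C_k\|c\|_\infty\|u[T]\|_k$.
\end{proof}

We apply this to $\RR(\hg_q+u)=0$, with $|q|$ and $\|u\|_\infty$ small. Here $b,c$ are smooth functions of $(x,q,u)$ which vanish at $(q,u)=0$. The term $F$ is a polynomial of degree two in $Du$, with coefficients smooth in $(x,q,u)$. It vanishes at $(u,Du)=0$, and by Lemma \ref{lem:lin} its linear part vanishes at $q=0$. With $m_u=\|u\|_\infty+\|Du\|_\infty$, Moser's estimates give
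\begin{equation}\label{eq:moser}
\begin{gathered}
m\le C(|q|+m_u),\qquad \|(b,c)\|_{H^k}\le C_k(|q|+\|u\|_{H^k}),\\
\|F\|_{H^{k-1}}\le C_k(|q|+m_u+m_u^2)\|u[T]\|_k .
\end{gathered}
\end{equation}
Taking $k=s$ and integrating in time, we obtain the following.

\begin{cor}\label{cor:r}
In Proposition \ref{prop:local}, after decreasing $\delta_\ell$, Lemma \ref{lem:energy} applies to $z=\Lambda^{s-1}u$, and
$$\int_Ir\,dT\le C_\ell(|q|+d)\,d .$$
\end{cor}

\section{Future complete spacetimes}\label{sec:global}

\begin{thm}\label{thm:global}
Let $\gamma$ be stable and integrable. Let $s>s_n$ and $0<\alpha<\alpha_0$, with $s_n$ and $\alpha_0$ as in \eqref{eq:sn} and \eqref{eq:lindecay}. There are $\delta,C>0$ such that all vacuum data $(g_0,k_0)\in H^s\times H^{s-1}$ with
$$\eps=\|g_0-\gamma\|_{H^s}+\|k_0-\gamma\|_{H^{s-1}}<\delta$$
have a vacuum development $\bg=e^{2T}g$ on $[0,\infty)\times M$ with the following properties.
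\begin{enumerate}
\item There is $q_*$ with $|q_*|\le C\eps$ such that $u=g-\hg_{q_*}$ satisfies, for all $T\ge0$,
\begin{equation}\label{eq:decay}
\|u[T]\|_s+\|Du\|_{L^2([T,T+1];L^\infty)}\le C\eps e^{-\alpha T}.
\end{equation}
\item If the data are smooth, then $g$ is smooth and $u\in\OO_\alpha$.
\item If $g$ is $C^1$, in particular if the data are smooth or $s>n/2+1$, then $\bg$ is future causally geodesically complete.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Suppose first that the data are smooth. Solve the reduced equation with the data \eqref{eq:data}, and put $h=g-\hg$. We advance in steps of a large length $\ell$, changing the reference equilibrium at each step. This is a discrete counterpart of the shadow metric of \cite{AM2}. Set
$$q_j=\Pi_0\big(h+\tfrac1{2a}\partial_Th\big)(j\ell),\qquad u_j=g-\hg_{q_j},\qquad d_j=\|u_j[j\ell]\|_s .$$
Then $|q_0|+d_0\le C\eps$.

If $|q_j|+d_j$ is small, the solution extends to $(j+1)\ell$ by Proposition \ref{prop:local}. The quantity $\Pi_0(u_j+\frac1{2a}\partial_Tu_j)$ equals $0$ at time $j\ell$, and $q_{j+1}-q_j$ at time $(j+1)\ell$. The map $q\mapsto\gamma_q$ is Lipschitz into $H^s$. Hence \eqref{eq:lindecay}, \eqref{eq:duhamel} and Corollary \ref{cor:r} give
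\begin{align*}
d_{j+1}+|q_{j+1}-q_j|&\le C\|u_j[(j+1)\ell]\|_s\\
&\le\big(C_1(1+\ell)e^{-\alpha_0\ell}+C_\ell(|q_j|+d_j)\big)d_j ,
\end{align*}
where $C_1$ is independent of $\ell$. Fix $\ell\ge1$ with $C_1(1+\ell)e^{-\alpha_0\ell}\le\half e^{-\alpha\ell}$. For small $\delta$, induction gives
$$d_{j+1}+|q_{j+1}-q_j|\le e^{-\alpha\ell}d_j,\qquad |q_j|+d_j\le C\eps$$
for all $j$. So the solution is global, and $q_j\to q_*$ with $|q_j-q_*|\le C\eps e^{-\alpha j\ell}$. Proposition \ref{prop:local} now gives \eqref{eq:decay}.

General data are limits in $H^s\times H^{s-1}$ of smooth vacuum data, by Lemma \ref{lem:dense}. The corresponding solutions satisfy \eqref{eq:decay} uniformly, and the equation bounds their second time derivatives in $H^{s-2}$. Along a subsequence the points $q_*$ converge, and the solutions converge in $C^0H^{s'}\cap C^1H^{s'-1}$ on bounded time intervals, for every $s'<s$. Taking $s'>s_n$, we may pass to the limit in the Einstein equations. The bound \eqref{eq:decay} persists by weak lower semicontinuity.

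(2) We show that all higher norms grow at most at one common exponential rate, and then interpolate. Use the operators $P,\Lambda,D$ of the Einstein metric $\gamma_{q_*}$. The equation for $u$ becomes
$$Pu=Qu+F+Su .$$
Here $b,c,F$ satisfy \eqref{eq:moser} without the terms $|q|$, and $S$ is a linear first order operator with smooth coefficients independent of $T$. Since $u\to0$ uniformly, Lemma \ref{lem:energy} applies for large $T$.

Let $k>s+1$ and $z=\Lambda^{k-1}u$. Then
$$\|\Lambda^{k-1}Su\|_{L^2}\le\|Sz\|_{L^2}+C_k\|u[T]\|_{k-1}\le C\|z[T]\|_1+C_k\|u[T]\|_s$$
by interpolation, with $C$ independent of $k$. Lemma \ref{lem:commute} therefore gives
$$r\le\big(C+C_k(m_u+m_u^2)\big)\|z[T]\|_1+C_k .$$
By \eqref{eq:decay}, $m_u+m_u^2$ is integrable on $[0,\infty)$. So \eqref{eq:duhamel} and Gronwall's inequality yield $\|u[T]\|_k\le C_ke^{C'T}$, with $C'$ independent of $k$. Interpolate this with \eqref{eq:decay} and let $k\to\infty$. We find $\|u[T]\|_l=O(e^{-\alpha'T})$ for all $l$ and all $\alpha'<\alpha$. The equation controls the higher time derivatives.

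(3) Since $g$ is uniformly close to $\hg$, we have $T\to\infty$ along every future inextendible causal geodesic $c$. Moreover $|\dot c|\le C\dot T$, and $p=-\bg(\partial_T,\dot c)$ is comparable to $e^{2T}\dot T$. The geodesic equation gives
$$\dot p=-\half(L_{\partial_T}\bg)(\dot c,\dot c)=-\bg(\dot c,\dot c)-\half e^{2T}(\partial_Tg)(\dot c,\dot c).$$
Hence $d(p^2)/dT\le Ce^{2T}+C\|\partial_Tg\|_\infty\,p^2$. As $\|\partial_Tg\|_\infty$ is integrable, $p\le Ce^T$. So $\dot T\le Ce^{-T}$, and the affine length of $c$ is infinite.
\end{proof}

For smooth data, completeness implies that $[0,\infty)\times M$ is the whole future of the initial slice in the maximal Cauchy development.

\section{Asymptotic data}\label{sec:ends}

In this section $\gamma$ is not assumed to be stable or integrable.

\begin{definition}
An {\bf end} is a germ $g\in\hg+\OO_+$ such that $e^{2T}g$ is vacuum. It is {\bf gauged} if $\Upsilon(g)=0$. Two ends are {\bf isometric} if their vacuum metrics are related by an isometry between neighbourhoods of $T=\infty$ which takes infinity to infinity.
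\end{definition}

\subsection{Solving from infinity}
Let $\sigma>0$ and let $\theta\in\OO_\sigma$ be a given field. We call
$$\FF(u)=-G^{\mu\nu}(x,\theta,u)D_\mu D_\nu u+H(x,\theta,u,Du)$$
\emph{admissible} if $G$ and $H$ are smooth near zero, the $G^{\mu\nu}$ act as scalars, and for $\theta=0$ we have $\FF(0)=0$ with linearization $P$. One example is $u\mapsto\RR(\hg+u)$. Another, for fixed $g\in\hg+\OO_\sigma$, is $\xi\mapsto-B_gK_g\xi$, with the index raised by $g$.

For $u\in\OO_\sigma$ and $w\in\OO_\beta$ with $\beta\ge\sigma$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\begin{aligned}
\FF(u+w)&=\FF(u)+Pw&&\mod\OO_{\beta+\sigma},\\
\Upsilon(\hg+u+w)&=\Upsilon(\hg+u)+Bw&&\mod\OO_{\beta+\sigma}.
\end{aligned}
\end{equation}

\begin{prop}\label{prop:back}
Let $\FF$ be admissible and $\beta\ge\sigma$.
\begin{enumerate}
\item If $u\in\OO_\sigma$ and $\FF(u)\in\OO_\beta$, then $\FF(u+w)=0$ for some $w\in\OO_\beta$.
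\item If $\beta>\mu_+$, then two solutions of $\FF=0$ in $\OO_\sigma$ which differ by an element of $\OO_\beta$ are equal.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:taylor} and Lemma \ref{lem:onto}, a correction in $\OO_\beta$ improves the error to $\OO_{\beta+\sigma}$. After finitely many steps we may assume $\beta>\mu_+$ in (1) too. Fix $k>n/2+1$ and numbers $0<\sigma'<\sigma$ and $\max(\mu_+,\sigma')<\mu<\beta'<\beta$.

The equation $\FF(u+w)=0$ has the form \eqref{eq:form} for $w$. Let $w$ be a smooth solution on $[T_1,j]$, with $T_1$ large, such that
\begin{equation}\label{eq:boot}
\|w[T]\|_k\le e^{-\sigma'T}.
\end{equation}
For $l\ge k$ and $z=\Lambda^{l-1}w$, Lemma \ref{lem:commute} and Moser's estimates give
$$r\le C_le^{-\sigma'T}\|w[T]\|_l+C_l\|\FF(u)\|_{H^{l-1}} .$$
For $T'\ge T$ we have $\omega(T-T')\le Ce^{\mu(T'-T)}$, and $e^{-\sigma'T}$ is integrable. So \eqref{eq:duhamel} and Gronwall's inequality give
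\begin{equation}\label{eq:back}
e^{\mu T}\|w[T]\|_l\le C_le^{\mu j}\|w[j]\|_l+C_l\int_T^je^{\mu T'}\|\FF(u)\|_{H^{l-1}}\,dT' ,
\end{equation}
with $C_l$ independent of $j$. Taking $\FF(u)=0$ and letting $j\to\infty$ proves (2).

For (1), use the classical local theory to solve backwards from $w_j[j]=0$. While \eqref{eq:boot} holds, \eqref{eq:back} gives $\|w_j[T]\|_l\le C_le^{-\beta'T}$. For $l=k$ this improves \eqref{eq:boot} when $T\ge T_1$, with $T_1$ independent of $j$. So $w_j$ exists on $[T_1,j]$, and the bound holds there for all $l$ and all $\beta'<\beta$. A subsequence converges locally smoothly to a solution $w\in\OO_\beta$.
\end{proof}

\begin{prop}\label{prop:vac}
Let $g\in\hg+\OO_\sigma$, and suppose that $\RR(g),\Upsilon(g)\in\OO_\beta$ with $\beta\ge\sigma$. Then $g+\OO_\beta$ contains a gauged end. If $g$ is invariant under a subgroup of $\Isom(M,\gamma)$, the end can be chosen invariant too.
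\end{prop}

\begin{proof}
Choose $v\in\OO_\beta$ with $Pv=-\RR(g)$, and put $\eta=\Upsilon(g)+Bv\in\OO_\beta$. By \eqref{eq:bianchi} and \eqref{eq:comm},
$$P\eta=P\Upsilon(g)-B\RR(g)\in\OO_{\beta+\sigma}.$$
So $w=v-J\eta$ satisfies $\Upsilon(g)+Bw=0$ and $\RR(g)+Pw=-JP\eta\in\OO_{\beta+\sigma}$. By \eqref{eq:taylor}, $g+w$ satisfies the hypothesis with $\beta+\sigma$ in place of $\beta$.

We may therefore assume $\beta>\mu_+$. Proposition \ref{prop:back}(1) gives $g'\in g+\OO_\beta$ with $\RR(g')=0$. Then $\Upsilon(g')\in\OO_\beta$ solves $B_{g'}K_{g'}\Upsilon=0$, so it vanishes by Proposition \ref{prop:back}(2). For invariance, average $v$ over the subgroup at each step, and use the uniqueness of $g'$.
\end{proof}

\subsection{Diffeomorphisms}
For a vector field $\xi\in\OO_+$, let $\exp\xi$ be the map $p\mapsto\exp_p\xi(p)$, defined by $\hg$. These maps form a group of germs of diffeomorphisms, and those with $\xi\in\OO_\beta$ form a subgroup. They act by
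$$\Phi\cdot g=e^{-2T}\Phi^*(e^{2T}g).$$
We call two ends in the same orbit \emph{equivalent}. For $g\in\hg+\OO_\sigma$ and $\xi\in\OO_\beta$ with $\beta\ge\sigma$,
\begin{equation}\label{eq:action}
(\exp\xi)\cdot g=g+K\xi\mod\OO_{\beta+\sigma}.
\end{equation}

\begin{lemma}\label{lem:gauge}
If $g\in\hg+\OO_\sigma$ is an end and $\Upsilon(g)\in\OO_\beta$ with $\beta\ge\sigma$, then $g$ is equivalent to a gauged end in $g+\OO_\beta$.
\end{lemma}

\begin{proof}
Let $\Psi=\exp\xi$. By \eqref{eq:tension}, $\Psi^{-1}\cdot g$ is gauged exactly when
$$-e^{2T}\tau(\Psi)-2a\,e^{-2\xi^0}\partial_T=0 .$$
Apply $(d\exp_p)^{-1}$ to the left side and call the result $\FF(\xi)$. Its principal part is $-g^{\mu\nu}D_\mu D_\nu\xi$. Its other terms depend smoothly on $(x,g,Dg,\xi,D\xi)$ and not on $T$. At $g=\hg$ its linearization is $-BK=P$. So $\FF$ is admissible, with $\theta=(g-\hg,Dg)$, and $\FF(0)=\Upsilon(g)$. Proposition \ref{prop:back}(1) gives a solution $\xi\in\OO_\beta$.
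\end{proof}

\begin{lemma}\label{lem:cmc}
Every end is foliated near infinity by CMC hypersurfaces. If $g$ and $g'$ are isometric ends, then $g$ is equivalent to $\iota^*g'$ for some $\iota\in\Isom(M,\gamma)$.
\end{lemma}

\begin{proof}
We seek a graph $T=\rho+f(x)$ with mean curvature $ne^{-\rho}$. After multiplication by $e^\rho$, this equation depends on $\rho$ only through the translate $g(\rho+\cdot)$. At $g=\hg$, $f=0$, its linearization is the invertible operator $\Delta-n$. The implicit function theorem in H\"older spaces gives a solution $f(\rho,\cdot)$ for large $\rho$. Differentiating the equation and using Schauder estimates shows that $f\in\OO_+$.

Pulling back by $\exp(f\partial_T)$, we may thus assume that the slices have mean curvature $ne^{-T}$. The shift lies in $\OO_+$. So the projections to $M$ of the normal curves converge exponentially, as do their derivatives with respect to the starting point. Labelling each curve by its limit gives an equivalent end with the same slices and zero shift.

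Put both $g$ and $g'$ in this form. An isometry takes a late slice $\{T=\rho\}$ to a compact spacelike hypersurface of mean curvature $ne^{-\rho}$. Comparing mean curvatures at the points of this hypersurface where $T$ is largest and smallest gives $\max T\le\rho\le\min T$. So the isometry preserves $T$, and hence the normal curves. It therefore has the form $(T,x)\mapsto(T,\iota(x))$. Letting $T\to\infty$ gives $\iota^*\gamma=\gamma$.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:class}
Let $(M,\gamma)$ be any closed connected Einstein space with $\Ric=-(n-1)\gamma$ and $n\ge3$. There is a map $W$ from $\HH$ to gauged ends, equivariant under $\Isom(M,\gamma)$ and with $W(0)=\hg$, such that the following hold for all $\beta>0$.
\begin{enumerate}
\item If $\phi-\phi'\in\OO_\beta$, then $W(\phi)-W(\phi')=\phi-\phi'$ modulo $\OO_{\beta+\alpha_1}$.
\item Every end is equivalent, and hence isometric, to some $W(\phi)$.
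\item Let $g,g'$ be ends isometric to $W(\phi),W(\phi')$. If $g-g'\in\OO_\beta$, then $\phi-\iota^*\phi'\in\OO_\beta$ for some $\iota\in\Isom(M,\gamma)$.
\end{enumerate}
In particular, $W$ induces a bijection from $\HH/\Isom(M,\gamma)$ onto the set of isometry classes of ends.
\end{thm}

\begin{proof}
Write $\phi=\phi_1+\dots+\phi_N$, where $\phi_j$ has rate $\alpha_j$. We add these components one at a time, starting from $g^{(0)}=\hg$. Suppose that $g^{(j-1)}\in\hg+\OO_{\alpha_1}$ is a gauged end. Since $P\phi_j=0$ and $B\phi_j=0$, \eqref{eq:taylor} shows that $\RR$ and $\Upsilon$ of $g^{(j-1)}+\phi_j$ lie in $\OO_{\alpha_j+\alpha_1}$. Proposition \ref{prop:vac} gives a gauged end
$$g^{(j)}\in g^{(j-1)}+\phi_j+\OO_{\alpha_j+\alpha_1}.$$
We fix one such end for each pair $(g^{(j-1)},\phi_j)$, taking $g^{(j)}=g^{(j-1)}$ if $\phi_j=0$. To do so equivariantly, pick one pair in each orbit of $\Isom(M,\gamma)$, choose an end invariant under its stabilizer, and transport it along the orbit. Set $W(\phi)=g^{(N)}$.

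(1) Let $j$ be the first index with $\phi_j\ne\phi_j'$. Then $\alpha_j\ge\beta$, and the two constructions have the same $g^{(j-1)}$. Modulo $\OO_{\alpha_j+\alpha_1}$ we have $W(\phi)=g^{(j-1)}+\sum_{i\ge j}\phi_i$, and likewise for $\phi'$. Subtraction gives the claim.

(2) Let $0<\sigma\le\alpha_1$ and $\beta\ge\sigma$. Suppose that $g$ is a gauged end with $w=g-W(\phi)\in\OO_\beta$. By \eqref{eq:taylor}, $Pw$ and $Bw$ lie in $\OO_{\beta+\sigma}$. Choose $v\in\OO_{\beta+\sigma}$ with $Pv=Pw$. Then $h=(1-JB)(w-v)$ satisfies $Ph=0$, $Bh=0$ and $w-h\in\OO_{\beta+\sigma}$. By Lemma \ref{lem:split},
\begin{equation}\label{eq:peel}
g-W(\phi)=\psi+K\xi\mod\OO_{\beta+\sigma},
\end{equation}
where $\psi\in\HH\cap\OO_\beta$, $\xi\in\OO_\beta$ and $P\xi=0$.

By \eqref{eq:action} and (1), the end $\exp(-\xi)\cdot g$ lies in $W(\phi+\psi)+\OO_{\beta+\sigma}$. In particular its gauge error lies in $\OO_{\beta+\sigma}$. By Lemma \ref{lem:gauge},
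\begin{equation}\label{eq:peel2}
g\ \text{ is equivalent to a gauged end in }\ W(\phi+\psi)+\OO_{\beta+\sigma}.
\end{equation}

An arbitrary end lies in $\hg+\OO_\sigma$ for some $\sigma\le\alpha_1$, and by Lemma \ref{lem:gauge} we may assume that it is gauged. Start from $\phi=0$, $\beta=\sigma$, and apply \eqref{eq:peel2} until $\beta>\mu_+$. Proposition \ref{prop:back}(2) then shows that the resulting end equals $W(\phi)$.

(3) By Lemma \ref{lem:cmc} and equivariance, after moving $\phi$ and $\phi'$ by isometries of $\gamma$ we may assume that $g,g'$ are equivalent to $W(\phi),W(\phi')$. Then $W(\phi)-(\exp\xi)\cdot W(\phi')\in\OO_\beta$ for some $\xi\in\OO_\sigma$, with $0<\sigma\le\alpha_1$. Put $\psi=\phi-\phi'\in\OO_\sigma$.

Suppose that $\psi,\xi\in\OO_\rho$ with $\sigma\le\rho<\beta$, and let $\rho'=\min(\beta,\rho+\sigma)$. By (1) and \eqref{eq:action}, $\psi-K\xi\in\OO_{\rho'}$. Applying the $\TT$ projection and $\Xi$ gives $\psi,\xi\in\OO_{\rho'}$. After finitely many steps, $\psi\in\OO_\beta$.

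The last assertion follows from (2), and from (3) with $g=g'$ and $\beta>\alpha_N$.
\end{proof}

Taking $\phi'=0$ in (1) and (3) gives the exact rates.

\begin{cor}\label{cor:rates}
Let $g$ be an end which is not isometric to the cone. Then there is a largest $\beta$ for which $g$ is isometric to an end in $\hg+\OO_\beta$. It is one of $\alpha_1,\dots,\alpha_N$, and each of these values occurs. In particular, if $\gamma$ is stable, an end in $\hg+\OO_\beta$ with $\beta>n-1$ is isometric to the cone. For $n=3$ it suffices that $\beta>1$.
\end{cor}

By Theorem \ref{thm:global}(2), each smooth solution of that theorem defines an end over $\gamma_{q_*}$. Hence we have the following.

\begin{cor}
Each smooth spacetime of Theorem \ref{thm:global} has a CMC foliation near future infinity, and in suitable coordinates there it takes the form
$$e^{2T}\big(-dT^2+\gamma_{q_*}+\phi+w\big),\qquad \phi\in\HH,\quad w\in\OO_{2\alpha_1},$$
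where $\HH$ and $\alpha_1$ are those of $\gamma_{q_*}$. The rescaled metric thus converges like $O(t^{-\alpha_1})$. An extra factor $\log t$ is needed only when $\alpha_1=a$ and $a^2$ is a $\TT$ eigenvalue.
\end{cor}

\section{Scattering without loss of derivatives}\label{sec:noloss}

In general $W$ depends on choices, because a product of slow modes can decay more slowly than a fast mode. Condition \eqref{eq:nonres} rules this out, since it is equivalent to $2\mu_->\mu_+$. It also implies $\ker\LL=0$, so Theorem \ref{thm:global} applies with $q_*=0$.

\begin{thm}\label{thm:noloss}
Assume $\LL>8a^2/9$, which always holds if $n=3$. Then $W(\phi)$ is the only gauged end in $\hg+\phi+\OO_{2\mu_-}$, and $W$ commutes with translations in $T$. For each $s>s_n$ there are $\delta,C>0$ such that, with $\eps$ as in \eqref{eq:eps}, the following hold.
\begin{enumerate}
\item The development of smooth vacuum data with $\eps<\delta$ has an end isometric to $W(\phi)$, where $\|\phi[0]\|_s\le C\eps$.
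\item If $\phi\in\HH$ and $\|\phi[0]\|_s<\delta$, then $e^{2T}W(\phi)$ extends to a smooth vacuum metric on $[0,\infty)\times M$, whose data at $T=0$ satisfy
$$C^{-1}\|\phi[0]\|_s\le\eps\le C\|\phi[0]\|_s .$$
\end{enumerate}
\end{thm}

\begin{proof}
Since $\alpha_1\ge\mu_-$, Theorem \ref{thm:class}(1) gives $W(\phi)\in\hg+\phi+\OO_{2\mu_-}$. Uniqueness follows from Proposition \ref{prop:back}(2). The equations are autonomous, so $W$ commutes with translations.

We next find an almost conserved quantity. For a small smooth solution $g=\hg+u$ of the reduced equation, let $z=\Lambda^{s-1}u$ and
$$Y(T)=E(T)+\|U(-T)z_-[T]\|_1 ,$$
with $E$ as in Lemma \ref{lem:energy}. Then $Y(T)$ is equivalent to $\|U(-T)u[T]\|_s$, uniformly in $T\ge0$. In particular $\|u[T]\|_s\le C\omega(T)Y(T)$. By \eqref{eq:dE}, $|\partial_TY|\le C\omega(-T)r$.

Let $j\ge0$ be an integer and let $i$ be either $j$ or $j+1$. If $Y(i)$ is small, the solution exists on $[j,j+1]$ by Proposition \ref{prop:local}. Corollary \ref{cor:r} then gives
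$$|Y(j+1)-Y(j)|\le\rho_jY(i)^2,\qquad \rho_j=C(1+j)^3e^{-(2\mu_--\mu_+)j}.$$
The $\rho_j$ are summable. By induction, both upwards and downwards, there is therefore $\delta'>0$ with the following property. If $Y(j_0)<\delta'$ for one integer $j_0\ge0$, then the solution exists on $[0,\infty)$, and
\begin{equation}\label{eq:Y}
\half Y(j_0)\le Y(j)\le2Y(j_0)\qquad\text{for all integers } j\ge0 .
\end{equation}
Also, since $2\mu_->\mu_+$,
\begin{equation}\label{eq:limit}
U(-T)u[T]\to h[0]\quad\text{whenever } Ph=0\ \text{ and }\ u-h\in\OO_{2\mu_-}.
\end{equation}

(1) By Theorem \ref{thm:global}, $u\in\OO_\sigma$ for some $\sigma>0$. Then $Pu\in\OO_{2\sigma}$. All homogeneous solutions lie in $\OO_{\mu_-}$, so Lemma \ref{lem:onto} gives $u\in\OO_{\min(2\sigma,\mu_-)}$. By repetition, $u\in\OO_{\mu_-}$.

Now apply \eqref{eq:peel} and \eqref{eq:peel2} to $g-W(0)$, with $\beta=\sigma=\mu_-$. They give a solution $h=\phi+K\xi$ of $Ph=0$, with $\phi\in\HH$ and $u-h\in\OO_{2\mu_-}$. Together with the uniqueness proved above, they also show that $g$ is equivalent to $W(\phi)$. The $\TT$ projection is bounded on Sobolev spaces, so \eqref{eq:Y} and \eqref{eq:limit} give
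$$\|\phi[0]\|_s\le C\|h[0]\|_s\le CY(0)\le C\eps .$$

(2) We may assume $\phi\ne0$. For $g=W(\phi)$, \eqref{eq:limit} gives $Y(j_0)\le C\|\phi[0]\|_s$ for large $j_0$. By \eqref{eq:Y}, $g$ extends to $[0,\infty)$, with $\|u[0]\|_s\le C\|\phi[0]\|_s$. The field $\Upsilon$ solves a linear wave equation and vanishes for large $T$, so the extension is vacuum. The induced data satisfy $\eps\le C\|u[0]\|_s$, which is the upper bound.

The extension is future complete by the proof of Theorem \ref{thm:global}(3). It is therefore isometric to the development of the same data considered in (1). By Theorem \ref{thm:class}, the asymptotic datum found in (1) is $\iota^*\phi$ for an isometry $\iota$ of $\gamma$. After decreasing $\delta$, (1) gives the lower bound.
\end{proof}

\begin{remark}
By \eqref{eq:Y}, the solutions in (1) satisfy $\|u[T]\|_s\le C\eps\|U(T)\|$, and this passes to rough data by approximation. For the Milne model and any $s>2$ the bound is $C\eps\,t^{-1}$, or $C\eps\,t^{-1}(1+\log t)$ if $\gamma$ has nonzero trace-free Codazzi tensors.
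\end{remark}

\appendix

\section{Smooth approximation of vacuum data}

\begin{lemma}\label{lem:dense}
Let $s>s_n$. Every solution of the vacuum constraints which is sufficiently close to $(\gamma,\gamma)$ in $H^s\times H^{s-1}$ is a limit in that space of smooth solutions.
\end{lemma}

\begin{proof}
For any pair $(g,k)$ of symmetric tensors on $M$ near $(\gamma,\gamma)$, impose the constraints on
$$\big(e^{2f}g,\ e^{2f}(k+\CK_gY)\big),$$
where $\CK_gY$ is the trace-free part of $L_Yg$. Since $s>\max(2,n/2)$, the constraints define a smooth map from $(g,k,f,Y)\in H^s\times H^{s-1}\times H^s\times H^s$ to $H^{s-2}$. Its derivative in $(f,Y)$ at $(\gamma,\gamma,0,0)$ is the isomorphism
$$(f,Y)\mapsto\big(2(n-1)(n-\Delta)f,\ \dv\CK Y\big).$$
So there is a unique small solution $(f,Y)$. It depends continuously on $(g,k)$, and it vanishes when $(g,k)$ already solves the constraints.

If $(g,k)$ is smooth, then $(f,Y)$ solves a semilinear elliptic system with smooth coefficients, which is at most quadratic in first derivatives. As $s>n/2$, the nonlinear terms lie in $H^{s-2+\eta}$ for some $\eta>0$, and elliptic bootstrapping shows that $(f,Y)$ is smooth. Apply this to any sequence of smooth pairs converging to the given data.
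\end{proof}

\end{document}
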